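\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{note}{Note}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
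\newcommand{\sld}{\mathfrak{sl}_d}

\title{Stretching of material lines at the Kolmogorov rate for the stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that material lines carried by Leray solutions of the 2D or 3D stochastic Navier--Stokes equations stretch at Batchelor's rate $(\eps/\nu)^{1/2}$, up to a power of $|\log\nu|$, for a fixed forcing of finite power $\eps$ with a slowly decaying spectrum. In particular, the Lagrangian Lyapunov exponent diverges in the inviscid limit. The proof uses partial regularity along trajectories and an exact, localized control at the Kolmogorov scale.
\end{abstract}

\section{Introduction}

Let $d\in\{2,3\}$ and consider a randomly stirred fluid on $\T^d=(\R/2\pi\Z)^d$,
\begin{equation}\label{eq:sns}
\begin{cases}
\dif u+(u\cdot\nabla u+\nabla p)\,\dif t=\nu\Delta u\,\dif t+\dif W,\\
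\nabla\cdot u=0,
\end{cases}
\qquad
W_t=\sum_{k\in\Z^d\setminus\{0\}}\sum_{i=1}^{d-1}q_k\,e_{k,i}\,W^{k,i}_t .
\end{equation}
The $W^{k,i}$ are independent standard Brownian motions and $q_k=q_{-k}>0$. For each pair $\pm k$, the fields $e_{\pm k,i}$ are $\sqrt2\,e\cos(k\cdot x)$ and $\sqrt2\,e\sin(k\cdot x)$, with $e$ running over an orthonormal basis of $k^\perp$. The power of the forcing, the Kolmogorov length, and the Kolmogorov time are
\[
\eps:=\frac{d-1}{2}\sum_k q_k^2,\qquad \eta:=(\nu^3/\eps)^{1/4},\qquad \tau:=(\nu/\eps)^{1/2}.
\]
Our only hypothesis is the following one, in which $\kappa$ plays the role of the fraction of the power that is injected directly at wavenumbers comparable to $\eta^{-1}$.

\begin{assumption}\label{asmp}
We have $\eps<\infty$ and $\eta\le1$, and the numbers $s\in\N$ and $\kappa\in(0,1]$ satisfy
\[
q_k^2\ge\kappa\,\eps\,\eta^d\,(1+\eta|k|)^{-2s}\qquad\text{for all }k\ne0.
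\]
\end{assumption}

In three dimensions we must say which solutions we mean. Fix a smooth radial probability density $\rho$ supported in the unit ball, and put $\rho_h:=h^{-d}\rho(\cdot/h)$ and $Jf:=\rho_h*f$. Leray's regularization of~\eqref{eq:sns} is the well-posed equation
\begin{equation}\label{eq:leray}
\dif u^h+(Ju^h\cdot\nabla u^h+\nabla p^h)\,\dif t=\nu\Delta u^h\,\dif t+\dif W,\qquad\nabla\cdot u^h=0.
\end{equation}

\begin{definition}\label{def:leray}
A \emph{Leray solution with initial energy at most $E_0$} is a limit in law in $L^2_{\mathrm{loc}}([0,\infty);L^2(\T^d))$, along a sequence $h\to0$, of solutions to~\eqref{eq:leray} whose initial data are mean-zero, independent of $W$, and satisfy $\frac12\E\fint|u^h_0|^2\le E_0<\infty$. It is \emph{stationary} if its law is invariant under time shifts.
\end{definition}

The usual compactness argument, as in~\cite{FG}, shows that such limits exist for all finite-energy data and are martingale solutions of~\eqref{eq:sns}. Stationary ones arise from invariant measures of~\eqref{eq:leray}. For $d=2$ the definition includes the usual unique solution and every stationary solution. A Leray solution lies in $L^2_{\mathrm{loc}}H^1$, so it has a unique volume-preserving flow $\Phi_t$~\cite{DL}. The Jacobian of the flow, understood as a derivative in measure~\cite{LL}, is the solution of
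\begin{equation}\label{eq:jacobian}
\dot A_t(x)=\nabla u(t,\Phi_t(x))A_t(x),\qquad A_0(x)=I.
\end{equation}
Throughout, the particle label $x$ is uniformly distributed on $\T^d$ and independent of $u$, and $\P$ and $\E$ include the average over $x$. Our main result bounds the growth of line elements from both sides.

\begin{theorem}[Stretching on the Kolmogorov time scale]\label{thm:main}
For every $\delta\in(0,1)$ and $s\in\N$ there is $C(\delta,s)>0$ with the following property. Under Assumption~\ref{asmp}, let $u$ be a Leray solution with initial energy at most $E_0$, and let $\xi\colon\T^d\to S^{d-1}$ be measurable and deterministic. Then for every
\begin{equation}\label{eq:threshold}
t\ge C\kappa^{-1}\big(\tau\log(2/\kappa)+E_0/\eps\big)
\end{equation}
we have
\begin{equation}\label{eq:main}
\P\Big(C^{-1}\kappa\,\frac t\tau\le\log|A_t(x)\xi(x)|\le C\,\frac t\tau\Big)\ge1-\delta .
\end{equation}
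The same holds with $A_t^{-T}$ in place of $A_t$.
\end{theorem}

The matrix $A_t^{-T}$ transports surface elements and gradients of passive scalars, so these grow at the same rate. The constant does not depend on $\nu$, on $\eps$, or on the solution. By scaling, the theorem is also uniform in the size of the periodic box. For stationary solutions we may send $t\to\infty$.

\begin{corollary}[Quantitative Lagrangian chaos]\label{cor:lyapunov}
Under Assumption~\ref{asmp}, let $u$ be a stationary Leray solution. Then $\lambda:=\lim_{t\to\infty}t^{-1}\log\|A_t(x)\|$ exists and is strictly positive almost surely, and there is $c(s)>0$ such that
\[
c\,\kappa\,(\eps/\nu)^{1/2}\le\E\lambda\le(\eps/\nu)^{1/2}.
\]
\end{corollary}

We now hold the forcing fixed and let the viscosity vanish.

\begin{corollary}[Batchelor's rate in the inviscid limit]\label{cor:inviscid}
Fix $(q_k)$ with $\eps<\infty$. For all sufficiently small $\nu$ and every stationary Leray solution, the following hold with $c>0$ independent of $\nu$ and of the solution.
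\begin{enumerate}
\item[(a)] If $\inf_k q_k^2|k|^d\log^\gamma(2+|k|)>0$ for some $\gamma>1$, then
\[
c\,|\log\nu|^{-\gamma}(\eps/\nu)^{1/2}\le\E\lambda\le(\eps/\nu)^{1/2}.
\]
\item[(b)] If $\inf_k q_k^2|k|^{d+\alpha}>0$ for some $\alpha>0$, then $\E\lambda\ge c\,\nu^{-1/2+3\alpha/4}$. This diverges when $\alpha<2/3$.
\end{enumerate}
\end{corollary}

Part (a) applies to $q_k^2=|k|^{-d}\log^{-\gamma}(2+|k|)$ for any $\gamma>1$. This is the spectrum $|k|^{-d}$ from the renormalization group theory of turbulence~\cite{DM,YO}, with a logarithm inserted to make the power finite. The share of the power injected at or below the Kolmogorov length then tends to zero with $\nu$. For a fluid started from rest, Theorem~\ref{thm:main} says that most line elements have been stretched by a factor $\exp(\nu^{-1/2+o(1)})$ at time one.

The results have three limitations. The forcing must act on all modes, so we say nothing about stirring confined to large scales. The logarithmic gap in (a) is not closed. In three dimensions we treat every limit of~\eqref{eq:leray}, but not arbitrary weak solutions.

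\subsection{Background}

Batchelor~\cite{Bat} argued in 1952 that material line and surface elements in homogeneous turbulence grow exponentially, at a rate set by the smallest eddies. In Kolmogorov's theory this rate is a multiple of $\tau^{-1}$. Cocke~\cite{Coc} deduced from isotropy that elements lengthen on average, without obtaining a rate. Simulations, such as those of Girimaji and Pope~\cite{GP}, find $\lambda\tau$ of order $10^{-1}$. The upper bound $\lambda\tau\le C$ is a known consequence of the energy balance; see Fouxon, Feinberg, K\"apyl\"a, and Mond~\cite{FFKM}. These authors also explain why intermittency is expected to make $\lambda\tau$ decay like a small power of the Reynolds number. Corollary~\ref{cor:inviscid}(a) rules out such a correction for the forcings that it covers.

Lower bounds are harder, because stretching at one time can be undone later. For flows that are white in time, positivity of $\lambda$ follows from the work of Baxendale~\cite{Bax}. The work closest to ours is that of Bedrossian, Blumenthal, and Punshon-Smith~\cite{BBP}. They prove $\lambda>0$ for the 2D stochastic Navier--Stokes equations and for a hyperviscous version of the 3D equations, with power-law forcing of the high modes. For later extensions to degenerate forcing in two dimensions, see~\cite{CZ} and the references there. These proofs apply Furstenberg's criterion~\cite{Fur} at a fixed viscosity. They proceed by contradiction and require a well-posed equation. We know of no earlier lower bound on $\lambda$ that remains positive as $\nu\to0$, in either dimension.

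\subsection{Sketch of the main contributions}

We divide time into windows slightly shorter than $\tau$, and we condition on the entire velocity field and on the particle position at the ends of all windows. The Jacobians across the windows then become independent. Our main task is to show that each of them still contains randomness of size $\sqrt\kappa$. Given this, a spectral gap on $L^2(\R^d)$ produces logarithmic growth of order $\kappa$ per window. The use of this representation for matrix products is due to Virtser~\cite{Vir}, and it was extended to non-stationary products by Goldsheid~\cite{Gol}. They assume a spectral gap for the driving Markov chain. The conditioning lets us do without one, which matters because the fluid cannot be expected to forget its state in time $\tau$.

To exhibit the remaining randomness we change the noise inside one window, using Girsanov's theorem as is customary for stochastic fluids~\cite{EMS}. The change alters the Jacobian and leaves the final velocity field and the path of the particle exactly as they were. It is concentrated in a ball of radius about $\eta$ that travels with the particle. With high probability the flow is regular in this ball, even in three dimensions. For this we adapt Vasseur's Galilean form~\cite{Vas} of the Caffarelli--Kohn--Nirenberg criterion~\cite{CKN}, which Choi and Vasseur~\cite{CV} extended to Leray's regularization. The noise is handled by subtracting a stochastic convolution, as in~\cite{FR}.

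The principal new ingredient is the control itself. Adding a smooth bump $w$ to the velocity requires a force containing $w\cdot\nabla u$, which is too rough to be a shift of the noise. Solving the Stokes equation would remove this term, but it would spread the perturbation into regions where we know nothing about $u$. We instead invert the Stokes operator approximately, infinitely many times, with kernels of radius about $2^{-n}$ at step $n$. The radii are summable. The corrections decay like $2^{-cn^2}$, which pays for any number of derivatives on the truncation errors. The resulting force is smooth, although $u$ is only known to be H\"older continuous.

\section{Overview and notation}

\subsection{Setting and notation}

\begin{note}
Constants $C$ and $c$, and those implicit in $\lesssim$, are absolute unless a dependence is indicated. We write $o_h(1)$ for a quantity that tends to zero as $h\to0$ with everything else fixed.
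\end{note}

For matrices, $\|\cdot\|$ is the operator norm and $|\cdot|$ is the Hilbert--Schmidt norm, and $\sld$ is the space of traceless matrices. We write $\Pi$ for the Leray projection, and our convention is $\nabla\cdot(f\otimes b)=b\cdot\nabla f$ when $\nabla\cdot b=0$. Functions on a torus are identified with periodic functions on $\R^d$. The ball of radius $r$ about the origin, or its image in the torus, is $B_r$. Sobolev norms use unnormalized Lebesgue measure, and in mixed norms the time variable comes first.

\subsection{\textit{A priori} estimates for the regularized equation}

Since $\|Jf\|_{L^\infty}\le C(h)\|f\|_{L^2}$, the standard two-dimensional theory~\cite[Chapter 2]{KS} applies to~\eqref{eq:leray} in both dimensions. There is a pathwise unique solution in $C_tL^2\cap L^2_tH^1$. It is an adapted measurable function of the data and the noise, and it is a Markov process. It\^o's formula gives
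\begin{equation}\label{eq:energy}
\nu\,\E\int_0^t\fint|\nabla u^h|^2\le E_0+\eps t,\qquad\sup_h\E\sup_{[0,t]}\|u^h\|_{L^2}^2<\infty .
\end{equation}
Let $\Phi^h_t$ be the smooth volume-preserving flow of $Ju^h$, and let $A^h_t:=\nabla\Phi^h_t$. The next two statements are routine and are proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:apriori}
We have $\fint|\nabla^2p^h|\le C\fint|\nabla u^h|^2$ at almost every time. For any $0<t_1<t_2$,
\[
\P\Big(\sup_{[t_1,t_2]}\|u^h\|_{C^{3/4}(\T^d)}>h^{-11}\Big)=o_h(1).
\]
\end{proposition}

\begin{proposition}[Convergence of Jacobians]\label{prop:limit}
If $u^h\to u$ as in Definition~\ref{def:leray}, then $A^h_t(x)\xi(x)\to A_t(x)\xi(x)$ in law for every $t$ and every measurable $\xi$. The same holds for the inverse transposes.
\end{proposition}

\subsection{Reduction to the regularized equation}

All the results of the introduction follow from a bound that is uniform in $h$, which we prove in Section~\ref{sec:growth}.

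\begin{theorem}\label{thm:regularized}
For every $\delta\in(0,1)$ there is $C(\delta,s)>0$ such that, for $u^h$ as in Definition~\ref{def:leray}, $\xi$ as in Theorem~\ref{thm:main}, and $t$ satisfying~\eqref{eq:threshold},
\[
\P\big(\log|A^h_t(x)\xi(x)|\ge C^{-1}\kappa t/\tau\big)\ge1-\delta-o_h(1).
\]
The same holds with $(A^h_t)^{-T}$ in place of $A^h_t$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is a closed condition, so it passes to the limit by Proposition~\ref{prop:limit}. The first bound in~\eqref{eq:energy} holds for $u$ by lower semicontinuity. Since $\Phi_t$ preserves volume,
\begin{equation}\label{eq:upper}
\E\log\|A_t^{\pm1}\|\le\E\int_0^t\fint|\nabla u|\le\frac t\tau\Big(1+\frac{E_0}{\eps t}\Big)^{1/2}.
\end{equation}
As $\log\|A_t^{\pm1}\|\ge0$, Markov's inequality gives the upper bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lyapunov}]
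The maps $(u,x)\mapsto(u(t+\cdot),\Phi_t(x))$ preserve the law of $(u,x)$, and $A_t$ is a cocycle over them. By~\eqref{eq:upper} and Kingman's theorem, $\lambda$ exists almost surely and $\E\lambda\le\tau^{-1}$. Letting $t\to\infty$ in~\eqref{eq:main} gives $\P(\lambda\ge C(\delta,s)^{-1}\kappa/\tau)\ge1-\delta$ for every $\delta$. This implies the remaining claims.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inviscid}]
Put $y:=1+\eta|k|$, so that $|k|\le y/\eta$ and $\log(2+|k|)\le(1+\log y)\log(2+\eta^{-1})$. In case (a), Assumption~\ref{asmp} therefore holds with $s=2$ and $\kappa=c\log^{-\gamma}(2+\eta^{-1})$. In case (b) it holds with $2s\ge d+\alpha$ and $\kappa=c\eta^\alpha$. Here $c$ is independent of $\nu$, and $\eta$ is a fixed multiple of $\nu^{3/4}$.
\end{proof}

\subsection{Kolmogorov units and steering the Jacobian}\label{ss:units}

From here until the appendix we work with~\eqref{eq:leray} and drop the superscript $h$. Given $\mu\in(0,1/4]$, we measure lengths in units of $\ell:=\mu\eta$ and times in units of $\ell^2/\nu=\mu^2\tau$, and we keep the names $u$, $W$, $q_k$, and $h$. The Jacobian is unchanged. The viscosity becomes $1$, the domain becomes a torus $\T$ of side $2\pi/\ell$, and $q_k^2$ is multiplied by $\mu^4/\eps$, so the power becomes $\mu^4$.

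In these units Assumption~\ref{asmp} implies $q_k^2\ge\kappa\mu^{4+2s}\ell^d(1+\ell|k|)^{-2s}$, where $\ell k$ is the wave vector of $e_{k,i}$. By Plancherel's identity,
\begin{equation}\label{eq:CM}
\sum_{k,i}q_k^{-2}\Big(\fint g\cdot e_{k,i}\Big)^2\le C(s)\,\kappa^{-1}\mu^{-4-2s}\,\|g\|_{H^s(\T)}^2 .
\end{equation}
The energy bound~\eqref{eq:energy} becomes
\begin{equation}\label{eq:D}
\sum_{j=0}^{n-1}\cD_j\le n+n_0,\qquad\text{where}\quad\cD_j:=\mu^{-4}\,\E\int_j^{j+1}\fint|\nabla u|^2,\quad n_0:=1\vee\Big\lceil\frac{E_0}{\eps\mu^2\tau}\Big\rceil .
\end{equation}

Let $\Omega$ be the space of triples $(u_0,x,W)$ with their product law. We define
\[
X_t:=\Phi_t(x),\qquad\sigma_j:=(u(j),X_j),\qquad M_j:=A_{j+1}(x)A_j(x)^{-1}.
\]
Since the flow preserves volume, $X_t$ is uniform and independent of $u$ for each fixed $t$. The central estimate of the paper says that we can change one $M_j$ cheaply without changing any $\sigma_i$.

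\begin{proposition}[Steering]\label{prop:steering}
For every $\theta\in(0,1/4]$ there are $\mu_0(\theta),c_0(\theta,s)\in(0,\theta]$ with the following property. Let $\mu\in[\mu_0/2,\mu_0]$ and $a:=c_0\sqrt\kappa$. For every integer $j\ge0$ and all small $h$ there is an event $G_j$ with
\[
\P(G_j^c)\le\theta(1+\cD_j)+o_h(1),
\]
on which $|M_j^{\pm1}-I|\le\theta$. Moreover, for every $Z\in\sld$ with $|Z|\le1$ there are a measurable map $T\colon\Omega\to\Omega$ and a random variable $\cE>0$ such that:
\begin{enumerate}
\item[(i)] $\E|\cE-1|\le\theta$, and $\E[\cE\,(\Psi\circ T)]=\E\Psi$ for every measurable $\Psi\ge0$;
\item[(ii)] almost surely on $G_j$, we have $\sigma_i\circ T=\sigma_i$ for all $i$, $M_i\circ T=M_i$ for all $i\ne j$, and
\[
M_j\circ T=M_j\exp(aZ')\quad\text{for some random }Z'\in\sld\text{ with }|Z'-Z|\le\theta .
\]
\end{enumerate}
\end{proposition}

The events $G_j$ are constructed in Section~\ref{sec:regularity} and the maps $T$ in Section~\ref{sec:control}. We first show how the proposition is used.

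\section{Exponential growth of the Jacobian}\label{sec:growth}

\subsection{A spectral gap conditional on the endpoints}

Let $\pi(M)f:=f\circ M^{-1}$ be the unitary representation of $\mathrm{SL}(d,\R)$ on $L^2(\R^d)$. Define $Z_1,\dots,Z_d\in\sld$ by $Z_iy:=y_i\mathbf e_{i+1}$, where $(\mathbf e_i)$ is the standard basis and indices are taken modulo $d$. We start with a form of Furstenberg's classical compactness argument.

\begin{lemma}\label{lem:kazhdan}
There are $\theta_1,c>0$ such that, whenever $0<a\le\theta_1$ and $Z_i'\in\sld$ satisfy $|Z_i'-Z_i|\le\theta_1$,
\[
\max_i\|\pi(e^{aZ_i'})f-f\|\ge ca\|f\|\qquad\text{for all }f\in L^2(\R^d).
\]
\end{lemma}

\begin{proof}
Let $N:=\lceil1/a\rceil$ and $g_i:=e^{NaZ_i'}$. Then $\|\pi(g_i)f-f\|\le N\|\pi(e^{aZ_i'})f-f\|$ and $|g_i-(I+Z_i)|\lesssim\theta_1$. If the lemma fails, there are therefore $g_i^{(n)}\to I+Z_i$ and unit vectors $f_n$ with $\|\pi(g_i^{(n)})f_n-f_n\|\to0$ for each $i$. Push $|f_n|^2\,\dif y$ forward to $S^{d-1}$. Any weak limit is a probability measure invariant under every $I+Z_i$.

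Since $(I+Z_i)^my=y+my_i\mathbf e_{i+1}$, no direction with $y_i\ne0$ is recurrent under $I+Z_i$. By Poincar\'e recurrence the limit measure is carried by $\{y_i=0\}$ for every $i$, which is impossible.
\end{proof}

Now fix $\theta\le\theta_1$ and $n\in\N$, take $\mu$ and $a$ as in Proposition~\ref{prop:steering}, and let $\Sigma$ be the $\sigma$-algebra generated by $\sigma_0,\dots,\sigma_n$. The pair $(\sigma_{j+1},M_j)$ is a function of $\sigma_j$ and of the noise increments on $[j,j+1]$. Disintegrating its law with respect to $\sigma_{j+1}$ shows that $M_0,\dots,M_{n-1}$ are independent given $\Sigma$. Using their conditional laws, we define the random contractions
\[
\cK_j:=\E[\pi(M_j)\mid\Sigma].
\]
Let $T_i$ and $\cE_i$ be given by Proposition~\ref{prop:steering} for the window $j$ and the matrix $Z_i$. Let $G_j':=G_j\cap\{\min_i\cE_i\ge1/2\}$. Then
\begin{equation}\label{eq:Gprime}
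1-\P(G_j')\le\theta(7+\cD_j)+o_h(1).
\end{equation}

\begin{lemma}\label{lem:gap}
There is $c_1>0$ such that $\|\cK_j\|\le\exp\big(-c_1a^2\,\P(G_j'\mid\Sigma)\big)$ almost surely.
\end{lemma}

\begin{proof}
Fix a unit vector $f$ and let $\Psi:=\|\pi(M_j)f-\cK_jf\|^2$, so that $\E[\Psi\mid\Sigma]=1-\|\cK_jf\|^2$. If $\Upsilon\ge0$ is $\Sigma$-measurable, then $\Upsilon\circ T_i=\Upsilon$ on $G_j$. Hence
\[
\E\big[1_{G_j'}\Upsilon\,(\Psi\circ T_i)\big]\le2\,\E\big[\cE_i\,((\Upsilon\Psi)\circ T_i)\big]=2\,\E[\Upsilon\Psi].
\]
This says that $\E[1_{G_j'}\Psi\circ T_i\mid\Sigma]\le2\,\E[\Psi\mid\Sigma]$. On $G_j$ we also have $\cK_j\circ T_i=\cK_j$, so by unitarity
\[
\|\pi(e^{aZ_i'})f-f\|^2=\|\pi(M_j\circ T_i)f-\pi(M_j)f\|^2\le2\,\Psi\circ T_i+2\Psi .
\]
Summing over $i$ and applying Lemma~\ref{lem:kazhdan} gives
\[
c^2a^2\,\P(G_j'\mid\Sigma)\le6d\,(1-\|\cK_jf\|^2).
\]
We finish by letting $f$ range over a countable dense subset of the unit sphere.
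\end{proof}

\subsection{Growth of line elements}

\begin{proof}[Proof of Theorem~\ref{thm:regularized}]
Let $\theta\le\theta_1$ be a small multiple of $\delta$. Choose $\mu\in[\mu_0/2,\mu_0]$ so that $n:=t/(\mu^2\tau)$ is an integer. Given a large absolute constant $K$, we may take $C(\delta,s)$ in~\eqref{eq:threshold} so large that
\begin{equation}\label{eq:n-large}
a^2n\ge K\Big(n_0+\log\frac1{a\theta}\Big).
\end{equation}
In particular $n\ge4n_0$. By~\eqref{eq:D} there is $m<n_0$, possibly depending on $h$, with $\cD_m\le2$. We factor the Jacobian as
\[
A_n=A^+M_mA_m,\qquad A^+:=M_{n-1}\cdots M_{m+1}.
\]

\textbf{Step 1 (the norm of $A^+$).}
Let $f$ be the indicator of $B_1$, normalized in $L^2$. If $\det M=1$, then $B_1\cap M^{-1}B_1$ contains $B_{1/\|M\|}$, so $\langle\pi(M)f,f\rangle\ge\|M\|^{-d}$. By conditional independence and Lemma~\ref{lem:gap},
\[
\E\big[\|A^+\|^{-d}\mid\Sigma\big]\le\langle\cK_{n-1}\cdots\cK_{m+1}f,f\rangle\le\exp\Big(-c_1a^2\sum_{m<j<n}\P(G_j'\mid\Sigma)\Big).
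\]
By~\eqref{eq:D} and~\eqref{eq:Gprime}, the variable $\sum_{j<n}(1-\P(G_j'\mid\Sigma))$ has mean at most $10\theta n$ for small $h$. So it is at most $n/4$ outside an event in $\Sigma$ of probability at most $40\theta$, and then the sum in the exponent is at least $n/2$. With $c_2:=c_1/(4d)$, Markov's inequality and~\eqref{eq:n-large} give
\begin{equation}\label{eq:step1}
\P\big(\log\|A^+\|\le c_2a^2n\big)\le40\theta+e^{-c_1a^2n/4}\le41\theta .
\end{equation}

\textbf{Step 2 (the direction of the line element).}
Let $e:=A_m\xi/|A_m\xi|$. Let $e^*$ be a unit top right singular vector of $A^+$, chosen as a measurable function of $A^+$, so that $|A^+y|\ge\|A^+\|\,|e^*\cdot y|$ for all $y$. We claim that
\begin{equation}\label{eq:step2}
\P\big(|e^*\cdot M_me|\le a\theta\big)\le C\theta+o_h(1).
\end{equation}
Apply Proposition~\ref{prop:steering} in the window $m$ with an arbitrary $Z$. On $G_m$, the map $T$ preserves $e$ and $e^*$, and it replaces $M_m$ by $M_m(I+aZ+O(a\theta))$. Since $\P(G_m^c)\le3\theta+o_h(1)$, property (i) bounds the left side of~\eqref{eq:step2} by
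\[
4\theta+o_h(1)+\P\big(G_m\cap\{|e^*\cdot M_me+a\,e^*\cdot M_mZe|\le Ca\theta\}\big).
\]
We average this over $Z$ in the unit ball of $\sld$. On $G_m$, the vector $y:=M_m^Te^*$ has length at least $1/2$. The linear functional $Z\mapsto y\cdot Ze$ on $\sld$ has squared norm $|y|^2-(y\cdot e)^2/d\ge1/8$. The last event thus confines $Z$ to a slab of width $C\theta$, and~\eqref{eq:step2} follows.

\textbf{Step 3 (conclusion).}
We have $\log|A_m\xi|\ge-\int_0^{n_0}|\nabla Ju(t,X_t)|\,\dif t$. By~\eqref{eq:D} the integral has mean at most $2\mu^2n_0$, so it exceeds $n_0$ with probability at most $2\theta$. Together with~\eqref{eq:n-large}--\eqref{eq:step2}, this shows that outside an event of probability $C\theta+o_h(1)$,
\[
\log|A_n\xi|\ge c_2a^2n-\log\frac1{a\theta}-n_0\ge\frac{c_2}2a^2n=\frac{c_2c_0^2}{2\mu^2}\,\frac{\kappa t}{\tau}.
\]

For the inverse transpose, we use $\|M^{-1}\|\ge\|M\|^{1/(d-1)}$ in~\eqref{eq:step1}. Steps 2 and 3 apply with every matrix replaced by its inverse transpose and $Z$ replaced by $-Z^T$.
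\end{proof}

\section{Regularity at the Kolmogorov scale}\label{sec:regularity}

\subsection{A local regularity criterion}

The next lemma is a version of the criteria in~\cite{CKN,Vas,CV} that allows a rough forcing. We give the proof, since we need it with forcing and uniformly in $h$. We use the nested cylinders
\[
\cC_i:=(i/16,1]\times B_{12-i},\qquad i=0,\dots,8.
\]

\begin{lemma}\label{lem:eps-reg}
There is $\zeta_0>0$ such that the following holds for $\zeta\le\zeta_0$ and $h\le1/16$. Let $U\in C_tL^2_{\mathrm{loc}}\cap L^2_tH^1_{\mathrm{loc}}$ and $z$ be divergence-free fields on $[0,1]\times\R^d$, and let $P\in L^2_tL^2_{\mathrm{loc}}$. Suppose that, with $v:=U+z$,
\begin{equation}\label{eq:U}
\partial_tU-\Delta U+Jv\cdot\nabla v+\nabla P=0,\qquad\int\rho\,U(t)=0\quad\text{for all }t,
\end{equation}
and that
\[
\|\nabla U\|_{L^2(\cC_0)}+\|\nabla^2P\|_{L^1(\cC_0)}+\|z\|_{L^\infty C^{3/4}(\cC_0)}\le\zeta .
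\]
Then $\|v\|_{L^\infty C^{3/4}(\cC_8)}\le C\zeta$.
\end{lemma}

\begin{proof}
Write $b:=Jv$, and let $0\le\chi(t,y)\le1$ be a smooth cutoff. We test~\eqref{eq:U} with $\chi^2U$, integrate the term $b\cdot\nabla z$ by parts, and use Young's inequality. This gives
\begin{multline}\label{eq:local-energy}
\frac{\dif}{\dif t}\|\chi U\|_{L^2}^2+\|\nabla(\chi U)\|_{L^2}^2\le C\int|U|^2\big(|\partial_t\chi|+|\nabla\chi|^2\big)+C\int\chi^2|z|^2|b|^2\\
+2\int\chi|U|^2\,b\cdot\nabla\chi-2\int\chi^2\,U\cdot\nabla P .
\end{multline}
We write $\|f\|_*^2:=\|f\|_{L^\infty L^2}^2+\|\nabla f\|_{L^2L^2}^2$.

\textbf{Step 1 (the local energy is small).}
By the Poincar\'e--Sobolev inequality, $U$, $v$, and $b$ are $O(\zeta)$ in $L^2L^6(\cC_1)$. Testing~\eqref{eq:U} with $\rho$ then shows that $\int\rho\nabla P$ is $O(\zeta)$ in $L^1(1/16,1)$. We normalize $\int\rho P=0$ and use $W^{2,1}\subset L^2$ to get $\|P\|_{L^1L^2(\cC_1)}\lesssim\zeta$.

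Let $\chi$ equal $1$ on $\cC_2$ and vanish near the parabolic boundary of $\cC_1$. The last two terms of~\eqref{eq:local-energy} are at most
\[
C\|\chi U\|_{L^2}\big(\|U\|_{L^4(B_{11})}\|b\|_{L^4(B_{11})}+\|P\|_{L^2(B_{11})}\big).
\]
So $\|\chi U\|_*^2\lesssim\zeta^2+\zeta\|\chi U\|_*$. By the parabolic Sobolev inequality, $U$, $v$, and $b$ are $O(\zeta)$ in $L^\infty L^2(\cC_3)\cap L^3(\cC_3)$.

\textbf{Step 2 (removing a smooth part).}
Let $F:=1_{\cC_3}\,v\otimes b$, so that $\|F\|_{L^{3/2}}\lesssim\zeta^2$. Let $\cO(t,y)$ be the kernel of $-1_{t>0}\,e^{t\Delta}\Pi\nabla\cdot$ on $\R^d$. It obeys the classical bounds $|\nabla^m\cO|\lesssim(\sqrt t+|y|)^{-d-1-m}$ for $m=0,1$. Define
\[
U_1:=\cO*F,\qquad P_1:=(-\Delta)^{-1}\nabla\cdot\nabla\cdot F,\qquad U_2:=U-U_1,\qquad P_2:=P-P_1 .
\]
Both $U_2$ and $P_2$ are $O(\zeta)$ in $L^1(\cC_3)$. In that cylinder $\Delta P_2=0$ and $(\partial_t-\Delta)U_2=-\nabla P_2$. Hence $U_2+\int_{1/4}^t\nabla P_2$ solves the heat equation in $\cC_4$. Interior estimates for harmonic and caloric functions give
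\begin{equation}\label{eq:smooth-part}
\|\nabla P_2\|_{L^1C^1(\cC_4)}+\|U_2\|_{L^\infty C^1(\cC_5)}\lesssim\zeta .
\end{equation}

\textbf{Step 3 (boundedness).}
Fix $(t_0,y_0)\in\cC_6$. Let $Q_r:=(t_0-r^2,t_0]\times(y_0+B_r)$, which lies in $\cC_5$ for $r\le1/4$. Put $\Lambda:=\sqrt\zeta$ and
\[
\cN(r):=\Big(\fint_{Q_r}|v|^3\Big)^{1/3}+\sup_{t_0-r^2<t\le t_0}\Big(\fint_{y_0+B_r}|v(t)|^2\Big)^{1/2}.
\]
We show by induction that $\cN(r)\le\Lambda$ for all dyadic $r\le1/4$. For $r\ge1/16$ this follows from Step 1. Suppose then that $r\le1/16$ and that $\cN(R)\le\Lambda$ for all dyadic $R\in[r,1/4]$.

Let $R\in[r,1/8]$ be dyadic. If $h\le R$, then $\fint_{Q_R}|b|^3\lesssim\cN(2R)^3$. If $h>R$, then $\|b\|_{L^\infty(Q_R)}\lesssim\cN(R')$ for the dyadic $R'\in[2h,4h)$. In both cases,
\begin{equation}\label{eq:scales}
\fint_{Q_R}\big(|U|^3+|b|^3+|F|^{3/2}\big)\lesssim\Lambda^3 .
\end{equation}
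Split $F=F'+F''$ with $F':=1_{Q_{2r}}F$. Let $P':=(-\Delta)^{-1}\nabla\cdot\nabla\cdot F'$ and $P'':=P-P'$. The kernel $\cO$ is locally in $L^{6/5}$, since $d\le3$. Young's inequality, scaling, and the Calder\'on--Zygmund inequality give
\[
\fint_{Q_r}|\cO*F'|^2\lesssim r^2\Lambda^4,\qquad\fint_{Q_r}|P'|^{3/2}\lesssim\Lambda^3 .
\]
For $F''$ we sum over the shells $Q_{2R}\setminus Q_R$. On such a shell, both $\cO$ and the kernel of the pressure gradient are $O(R^{-d-1})$ as seen from $Q_r$. With~\eqref{eq:smooth-part} and~\eqref{eq:scales}, we obtain
\[
\|\cO*F''\|_{L^\infty(Q_r)}+\|\nabla P''\|_{L^1L^\infty(Q_r)}\lesssim\zeta+\sum_{2r\le R\le1/16}R^{-d-1}\int_{Q_{2R}}|F|\lesssim\Lambda^2 .
\]
In particular $\fint_{Q_r}|U|^2\lesssim\Lambda^4$.

Now use~\eqref{eq:local-energy} with a standard cutoff between $Q_{r/2}$ and $Q_r$, and integrate by parts in the term containing $P'$ but not in the one containing $P''$. For $E:=r^{-d/2}\|\chi U\|_*$ we find
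\[
E^2\lesssim\Lambda^4+r^2\zeta^2\Lambda^2+r\Lambda^3+\Lambda^2E .
\]
Thus $E\lesssim\Lambda^{3/2}$. The parabolic Sobolev inequality gives $\cN(r/2)\lesssim E+\zeta\lesssim\Lambda^{3/2}$, which is at most $\Lambda$ when $\zeta_0$ is small. This completes the induction. By Lebesgue differentiation, $|v|\le\Lambda$ almost everywhere in $\cC_6$.

\textbf{Step 4 (H\"older continuity).}
We now have $|F|\le\zeta$ on $\cC_7$, as well as $\|F\|_{L^1}\lesssim\zeta^2$. The bounds on $\cO$ imply
\[
\int_0^1\!\!\int|\cO(t,y+y')-\cO(t,y)|\,\dif y\,\dif t\lesssim|y'|^{3/4}.
\]
They also show that $\cO*(1_{\cC_7^c}F)$ is $O(\zeta^2)$ in $L^\infty C^1(\cC_8)$. So $\|U_1\|_{L^\infty C^{3/4}(\cC_8)}\lesssim\zeta$. Since $v=U_1+U_2+z$, the lemma follows.
\end{proof}

\subsection{Regularity along a trajectory}

We return to the setting of Subsection~\ref{ss:units}. The velocity in the frame of the particle is
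\[
V(t,y):=u(t,X_t+y)-Ju(t,X_t),
\]
and it satisfies $JV(t,0)=0$.

\begin{proposition}\label{prop:good}
For every $\theta\in(0,1)$ there is $\mu_0(\theta)>0$ such that the following holds for $\mu\le\mu_0$ and every $j\ge0$. Outside an event of probability at most $\theta(1+\cD_j)+o_h(1)$, we have $\int_j^{j+1}|\nabla Ju(t,X_t)|\,\dif t\le\theta$ and, for almost every $t\in[j+\frac12,j+1]$,
\begin{equation}\label{eq:V-bounds}
\|V(t)\|_{C^{3/4}(B_2)}\le\theta,\qquad\|V(t)\|_{C^{3/4}(\T)}\le h^{-12}.
\end{equation}
\end{proposition}

\begin{proof}
The second bound in~\eqref{eq:V-bounds} fails with probability $o_h(1)$ by Proposition~\ref{prop:apriori}. For the other two, we shift time so that the window is $[0,1]$.

\textbf{Step 1 (a moving frame).}
Following~\cite{Vas}, let $\dot Y_t=(\rho*u)(t,Y_t)$ with $Y_0=X_0$. Like $X_t$, the point $Y_t$ is uniform and independent of $u$. Define $\dif\tilde W_t(y):=\dif W_t(Y_t+y)$. The process $Y$ is adapted and the covariance of $W$ is translation invariant, so $\tilde W$ has the law of $W$ by L\'evy's characterization. Put
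\[
\tilde u(t,y):=u(t,Y_t+y),\quad\tilde z(t):=\int_0^te^{(t-t')\Delta}\,\dif\tilde W_{t'},\quad v:=\tilde u-\int\rho\tilde u,\quad z:=\tilde z-\int\rho\tilde z .
\]
Since $\dot Y=\int\rho\tilde u$, the field $U:=v-z$ solves~\eqref{eq:U} with
\[
P(t,y):=p(t,Y_t+y)+y\cdot\frac{\dif}{\dif t}\int\rho\,(\tilde u-\tilde z).
\]

\textbf{Step 2 (smallness).}
By the uniformity of $X_t$ and $Y_t$ and by Proposition~\ref{prop:apriori},
\[
\E\int_{\cC_0}\big(|\nabla v|^2+|\nabla^2P|\big)+\E\int_0^1\big(|\nabla Ju|^2+|Ju-\rho*u|^2\big)(t,X_t)\,\dif t\lesssim\mu^4\cD_j .
\]
The Gaussian field $\tilde z$ is spatially homogeneous and is driven with power $\mu^4$. Summing over Fourier modes gives
\begin{equation}\label{eq:z-increments}
\E|\nabla\tilde z(t,y)|^2\lesssim\mu^4,\qquad\E|\tilde z(t,y)-\tilde z(t',y')|^2\lesssim\mu^4\big(|t-t'|+|y-y'|^2\big).
\end{equation}
By Kolmogorov's continuity criterion, $\E\|z\|_{L^\infty C^{3/4}(\cC_0)}\lesssim\mu^2$. Let $\zeta$ be a small multiple of $\theta$. If $\mu_0(\theta)$ is small, then with probability at least $1-\theta(1+\cD_j)$ the hypotheses of Lemma~\ref{lem:eps-reg} hold and also
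\[
\|\nabla v\|_{L^2(\cC_0)}+\int_0^1\big(|\nabla Ju|+|Ju-\rho*u|\big)(t,X_t)\,\dif t\le\zeta .
\]

\textbf{Step 3 (returning to the particle).}
On this event, consider $\Xi_t:=X_t-Y_t$. It starts at $0$ and solves
\[
\dot\Xi_t=(Ju-\rho*u)(t,X_t)+(\rho*v)(t,\Xi_t).
\]
While $|\Xi_t|\le1$, Poincar\'e's inequality bounds the last term by $C\|\nabla v(t)\|_{L^2(B_{12})}$. Hence $|\Xi_t|\le C\zeta<1$ on $[0,1]$. Finally $V(t,y)=v(t,\Xi_t+y)-Jv(t,\Xi_t)$, so Lemma~\ref{lem:eps-reg} gives the first bound in~\eqref{eq:V-bounds}.
\end{proof}

\section{Exact control and the steering estimate}\label{sec:control}

The first two subsections are deterministic, and we assume $h\le1/8$. We look for a new velocity of the form $u+w(t,\cdot-X_t)$ with $Jw(t,0)=0$, so that the particle keeps its path. Enforcing this constraint costs a time derivative. We can afford it because the nonlinear terms are better behaved at the origin than elsewhere, and the following norm records this.

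\begin{definition}
For a matrix field $F$ on $\R\times\T$, let $[F]$ be the least $M$ with the following property. For every $t$ we have $\|F(t)\|_{C^{3/4}(\T)}\le M$, and there is a linear map $L_t$ of norm at most $M$ with
\begin{equation}\label{eq:pointwise}
|F(t,y)-L_ty|\le M|y|^{3/2}\qquad\text{for }|y|\le1 .
\end{equation}
\end{definition}

\begin{lemma}\label{lem:product}
If $Jf(0)=Jf'(0)=0$, then $f\otimes Jf'$ satisfies~\eqref{eq:pointwise} with $M$ and the norm of the linear map bounded by $C\|f\|_{C^{3/4}(B_2)}\|f'\|_{C^{3/4}(B_2)}$.
\end{lemma}

\begin{proof}
Normalize both norms to be $1$. The term $(f-f(0))\otimes Jf'$ is $O(|y|^{3/2})$. For the term $f(0)\otimes Jf'$, we have $|f(0)|=|f(0)-Jf(0)|\le h^{3/4}$ and $\|Jf'\|_{C^{1,1/2}(B_1)}\lesssim h^{-3/4}$. Taylor's formula at the origin gives the claim.
\end{proof}

\subsection{A truncated Stokes operator}

We call an operator \emph{causal} if its output at time $t$ depends only on its input at times up to $t$.

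\begin{lemma}\label{lem:stokes}
For $r\in(0,1/8]$ there are causal linear operators $K_r$ and $R_r$, with values in the mean-zero divergence-free fields, with the following properties. If $F$ is supported in $[t_1,t_2]\times\overline B_\varrho$ with $\varrho\ge1/2$, then $K_rF$ is supported in $[t_1,t_2+r^2]\times\overline B_{\varrho+2r}$, and
\begin{gather*}
(\partial_t-\Delta)K_rF=\Pi\nabla\cdot F-R_rF,\qquad JK_rF(t,0)=0,\\
\|K_rF\|_{L^\infty C^1}\le Cr^{3/4}[F],\qquad\|R_rF\|_{L^\infty H^s}\le C(s)\,\varrho^{d/2}r^{-s-2}[F].
\end{gather*}
\end{lemma}

\begin{proof}
\textbf{Step 1 (truncated kernels).}
Let $\Gamma$ be the heat kernel, extended by zero to negative times. Multiply $\Gamma$ and the Newtonian kernel by smooth cutoffs equal to $1$ near the origin, and rescale. This produces $H_r$, supported in $[0,r^2]\times B_r$, and $N_r$, supported in $B_r$. Both have $L^1$ norm $O(r^2)$, and
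\[
(\partial_t-\Delta)H_r=\delta_0-\psi_r,\qquad-\Delta N_r=\delta_0-\phi_r .
\]
Here $\psi_r=r^{-d-2}\psi_1(t/r^2,y/r)$ and $\phi_r=r^{-d}\phi_1(y/r)$ are smooth and are supported in the same sets. Convolutions with $N_r$ and $\phi_r$ are in space only. Define
\[
K_r^0F:=(-\Delta+\nabla\nabla\cdot)(H_r*N_r*\nabla\cdot F),\qquad S_rF:=\psi_r*F+\phi_r*F-\psi_r*\phi_r*F .
\]
Both have the support claimed for $K_rF$, and $\|S_rF\|_{L^\infty C^m}\le C(m)r^{-m}[F]$. Since $-\Delta+\nabla\nabla\cdot=-\Delta\Pi$ and $H_r=\Gamma-\Gamma*\psi_r$, we have
\begin{equation}\label{eq:K0}
K_r^0F=H_r*\Pi\nabla\cdot(F-\phi_r*F)=\Gamma*\Pi\nabla\cdot(F-S_rF).
\end{equation}

\textbf{Step 2 (the $C^1$ bound).}
Let $(\Delta_j)_{j\ge-1}$ be the Littlewood--Paley blocks on $\R^d$. For $j\ge0$ we have $\|\Delta_j\Gamma\|_{L^1_{t,y}}\lesssim4^{-j}$, and therefore $\|\Delta_jH_r\|_{L^1_{t,y}}\lesssim r^2\wedge4^{-j}$. By~\eqref{eq:K0},
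\[
\|\Delta_jK_r^0F\|_{L^\infty C^1}\lesssim(r^2\wedge4^{-j})\,2^{5j/4}\,[F].
\]
The same bound holds for $j=-1$, directly from the definition of $K_r^0$. Summing gives $\|K_r^0F\|_{L^\infty C^1}\lesssim r^{3/4}[F]$.

\textbf{Step 3 (the velocity at the origin).}
Let $\mathbf c(t):=JK_r^0F(t,0)$. We claim that $|\dot{\mathbf c}|\lesssim r^{-2}[F]$. The block $j=-1$ contributes $O([F])$, because $\partial_tH_r=\Delta H_r+\delta_0-\psi_r$. For $j\ge0$,
\[
\partial_t\Delta_jK_r^0F=(\mathrm{id}+\Delta\Gamma*)\,\Delta_j\Pi\nabla\cdot(F-S_rF).
\]
The term containing $S_rF$ is $O(2^{-j}r^{-2}[F])$.

For the term containing $F$, let $k_{j,t}$ be the kernel of $Je^{t\Delta}\Delta_j\Pi\nabla\cdot$, for $t\ge0$. All its moments vanish. Since $\hat\rho(h\,\cdot)$ is a symbol of order zero uniformly in $h$,
\[
\int_{\R^d}\big(|k_{j,t}|+4^{-j}|\Delta k_{j,t}|\big)|y|^{3/2}\,\dif y\lesssim2^{-j/2}e^{-c4^jt}.
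\]
The bound~\eqref{eq:pointwise} holds on all of $\R^d$ with constant $2[F]$. After subtracting the linear part, we see that the term containing $F$ contributes $O(2^{-j/2}[F])$ to $\dot{\mathbf c}$. Summing over $j$ proves the claim, and it also gives a causal formula for $\dot{\mathbf c}$.

\textbf{Step 4 (conclusion).}
Let $\chi$ be a smooth matrix field supported in $B_{1/2}$, with divergence-free columns, that equals $I$ on $B_{1/4}$. It is obtained by cutting off stream functions or vector potentials. The operators
\[
K_rF:=K_r^0F-\chi\mathbf c,\qquad R_rF:=\Pi\nabla\cdot S_rF+\chi\dot{\mathbf c}-(\Delta\chi)\mathbf c
\]
have all the stated properties. For the last estimate we use the support of $S_rF$ and the boundedness of $\Pi$ on $H^s$.
\end{proof}

\subsection{A localized exact control}

Fix $\varphi\in C_c^\infty((1/2,3/4))$ with $\int\varphi=1$. Given $V$, we write
\[
F(w):=w\otimes JV+V\otimes Jw+w\otimes Jw .
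\]

\begin{proposition}[Exact control]\label{prop:control}
There is $\theta_2>0$ such that the following holds for $0<a\le\theta\le\theta_2$ and $h\le h_0(\theta)$. Let $V$ be a measurable divergence-free field on $[\frac12,1]\times\T$ that satisfies $JV(t,0)=0$ and~\eqref{eq:V-bounds} for every $t$. Let $Z\in\sld$ with $|Z|\le1$. Then there are mean-zero divergence-free fields $w\in C_tL^2\cap L^\infty C^1$ and $g$, depending measurably and causally on $V$, such that
\begin{gather}
\partial_tw-\Delta w+\Pi\nabla\cdot F(w)=g,\qquad w(\tfrac12)=w(1)=0,\label{eq:w}\\
Jw(t,0)=0,\qquad|\nabla Jw(t,0)-a\varphi(t)Z|\le Ca\theta,\qquad\|g\|_{L^\infty H^s}\le C(s)\,a .\label{eq:w-bounds}
\end{gather}
\end{proposition}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^\infty C^1$. Let $\chi_Z$ be a smooth divergence-free field, linear in $Z$, that is supported in $B_{1/2}$ and equals $Zy$ on $B_{1/4}$. Set $w_0:=a\varphi(t)\chi_Z(y)$ and $r_n:=2^{-n-3}$. With $w^{(n)}:=w_0+\dots+w_n$ and $w^{(-1)}:=0$, define recursively
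\[
F_n:=F(w^{(n)})-F(w^{(n-1)}),\qquad w_{n+1}:=-K_{r_n}F_n .
\]
Then $Jw_n(t,0)=0$ for every $n$, and
\begin{equation}\label{eq:Fn}
F_n=w_n\otimes J(V+w^{(n)})+(V+w^{(n-1)})\otimes Jw_n .
\end{equation}

\textbf{Step 1 (supports).}
Passing from $w_n$ to $F_n$ enlarges the spatial support by at most $h$. We have $\sum2r_n=1/2$ and $\sum r_n^2=1/48$. So $w_n$, $Jw_n$, and $F_n$ are supported in $[\frac12,\frac78]\times\overline B_{1+(n+1)h}$, and they vanish before $\varphi$ becomes nonzero.

\textbf{Step 2 (decay).}
We claim that, as long as $\|w_0\|+\dots+\|w_n\|\le2\|w_0\|$,
\begin{equation}\label{eq:Fn-bound}
[F_n]\le C\theta\,2^{n/4}\|w_n\| .
\end{equation}
Recall that $\|w_0\|\lesssim a\le\theta$. Lemma~\ref{lem:product}, applied to~\eqref{eq:Fn}, handles the condition~\eqref{eq:pointwise}. For the H\"older norm there are two cases. If $(n+1)h\le1/2$, then $w_n$ and $Jw_n$ are supported in $\overline B_{3/2}$, and we use the first bound in~\eqref{eq:V-bounds}. Otherwise we use the second bound, together with
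\[
h^{-12}\le(2n+2)^{12}\le\theta\,2^{n/4}.
\]
The last inequality holds for all $n>(2h)^{-1}-1$ once $h\le h_0(\theta)$. This proves~\eqref{eq:Fn-bound}.

Lemma~\ref{lem:stokes} now gives $\|w_{n+1}\|\le C_*\theta\,2^{-n/2}\|w_n\|$ with $C_*$ absolute. If $C_*\theta_2\le1/2$, induction shows that~\eqref{eq:Fn-bound} holds for all $n$ and that
\begin{equation}\label{eq:wn}
\|w_n\|\le Ca\,(C_*\theta)^n\,2^{-n(n-1)/4}.
\end{equation}

\textbf{Step 3 (the limit).}
Let $w:=\sum_nw_n$. It vanishes near $t=1/2$ and near $t=1$, and $\|w-w_0\|\lesssim a\theta$. This gives the first two statements in~\eqref{eq:w-bounds}. By construction,
\[
(\partial_t-\Delta)w^{(n+1)}+\Pi\nabla\cdot F(w^{(n)})=(\partial_t-\Delta)w_0+\sum_{m\le n}R_{r_m}F_m .
\]
By Lemma~\ref{lem:stokes}, \eqref{eq:Fn-bound}, and~\eqref{eq:wn},
\[
\sum_n\|R_{r_n}F_n\|_{L^\infty H^s}\le C(s)\,a\sum_n(n+1)^{d/2}\,2^{(s+3)n}\,2^{-n(n-1)/4}\le C(s)\,a .
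\]
So the right side converges to a field $g$ obeying~\eqref{eq:w-bounds}, and~\eqref{eq:w} follows as $n\to\infty$. The equation gives $\partial_tw\in L^\infty H^{-1}$, so $w\in C_tL^2$. Every step of the construction is measurable and causal.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:steering}}

\begin{proof}
Let $\theta'$ be a small absolute multiple of $\theta$. Let $\mu_0\le\theta$ and the event $G_j$ be given by Proposition~\ref{prop:good} with $\theta'$ in place of $\theta$. We will choose $c_0\le\theta'$. Shift time so that the window is $[0,1]$.

\textbf{Step 1 (the shift of the noise).}
For $t\in[\frac12,1]$, let $\hat V(t):=V(t)$ if~\eqref{eq:V-bounds} holds at time $t$ with $\theta'$, and let $\hat V(t):=0$ otherwise. This process is progressively measurable and always satisfies the hypotheses of Proposition~\ref{prop:control}. On $G_j$ it equals $V$ at almost every time. Let $w$ and $g$ be the fields associated to $\hat V$ and $Z$, extended by zero to other times. We define $T$ to fix the initial data and the label $x$, and to add $g(t,\cdot-X_t)\,\dif t$ to $\dif W_t$.

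Thus $T$ adds to $W^{k,i}$ the adapted drift $\beta^{k,i}_t:=q_k^{-1}\fint g(t,\cdot-X_t)\cdot e_{k,i}$. By~\eqref{eq:CM} and~\eqref{eq:w-bounds}, we surely have
\[
\int_0^1|\beta_t|^2\,\dif t\le C(s)\,\kappa^{-1}\mu^{-4-2s}a^2=C(s)\,\mu^{-4-2s}c_0^2\le\log(1+\theta^2),
\]
provided $c_0(\theta,s)$ is small. Let
\[
\cE:=\exp\Big(-\sum_{k,i}\int_0^1\beta_t^{k,i}\,\dif W_t^{k,i}-\frac12\int_0^1|\beta_t|^2\,\dif t\Big).
\]
Then $\E\cE=1$ and $\E\cE^2\le1+\theta^2$, and Girsanov's theorem gives (i). In particular, the preimage under $T$ of a null set is null, so $u\circ T$ almost surely solves~\eqref{eq:leray} with the shifted noise.

\textbf{Step 2 (the velocity and the particle).}
We work on $G_j$. Let $u':=u+w(t,\cdot-X_t)$. Since $JV(t,y)=Ju(t,X_t+y)-\dot X_t$, equation~\eqref{eq:w} says exactly that $u'$ solves~\eqref{eq:leray} with the shifted noise. The difference $D:=u\circ T-u'$ then solves an equation without noise, and
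\[
\frac{\dif}{\dif t}\|D\|_{L^2}^2\le C(h)\,\|\nabla u'\|_{L^2}\|D\|_{L^2}^2 .
\]
So $u\circ T=u'$. This field equals $u$ outside the time interval $(\frac12,1)$. Since $Ju'(t,X_t)=Ju(t,X_t)$, we also have $X\circ T=X$. Hence $T$ preserves every $\sigma_i$, and every $M_i$ with $i\ne j$.

\textbf{Step 3 (the Jacobian).}
Let $A_t$ and $A_t'$ be the Jacobians along $X$ for $Ju$ and $Ju'$, started from $I$ at the beginning of the window. On $G_j$ we have $|A_t^{\pm1}-I|\le C\theta'\le\theta$ for $t\in[0,1]$. The matrix $\mathsf B_t:=A_t^{-1}A_t'$ solves
\[
\dot{\mathsf B}_t=A_t^{-1}\,\nabla Jw(t,0)\,A_t\,\mathsf B_t,\qquad\mathsf B_0=I .
\]
By~\eqref{eq:w-bounds} and $a\le\theta'$, we get $\mathsf B_1=I+aZ+O(a\theta')$. Since $\det\mathsf B_1=1$, the matrix $Z':=a^{-1}\log\mathsf B_1$ is traceless, and $|Z'-Z|\le C\theta'\le\theta$. As $M_j\circ T=M_j\mathsf B_1$, this proves (ii).
\end{proof}

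\appendix
\section{\textit{A priori} bounds and removal of the regularization}\label{app}

Here we use the original units. Let $z(t):=\int_0^te^{\nu(t-t')\Delta}\,\dif W_{t'}$. As in~\eqref{eq:z-increments}, its norms in $L^\infty C^{3/4}$ and $L^2H^1$ over bounded time intervals have finite mean, and its law does not depend on $h$. For $t_0\le t$,
\begin{equation}\label{eq:duhamel}
(u^h-z)(t)=e^{\nu(t-t_0)\Delta}(u^h-z)(t_0)-\int_{t_0}^te^{\nu(t-t')\Delta}\,\Pi\nabla\cdot(u^h\otimes Ju^h)(t')\,\dif t' .
\end{equation}
Except in the pressure bound, constants in this appendix may depend on everything but $h$.

\subsection{Bounds on the pressure and the H\"older norm}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
By the div-curl theorem of Coifman, Lions, Meyer, and Semmes~\cite{CLMS}, if $f$ and $b$ are divergence-free on $\R^d$, then $\sum_{i,j}\partial_ib_j\,\partial_jf_i$ has Hardy space norm at most $C\|\nabla f\|_{L^2}\|\nabla b\|_{L^2}$. The Riesz transforms are bounded on that space, so the Hessian of $(-\Delta)^{-1}\nabla\cdot\nabla\cdot(f\otimes b)$ obeys the same bound in $L^1$.

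We apply this to compactly supported divergence-free fields that agree with $u^h$ and $Ju^h$ on a neighborhood of a period cell, obtained by cutting off their potentials. The resulting pressure differs from $p^h$ on that neighborhood by a harmonic function with $L^2$ norm at most $C\|\nabla u^h\|_{L^2}^2$. The first claim follows from interior estimates.

For the second claim, \eqref{eq:energy} shows that $\|u^h\|_{L^2}+\|z\|_{C^{3/4}}\le h^{-1}$ on $[0,t_2]$ with probability $1-o_h(1)$. On this event $\|Ju^h\|_{L^\infty}\le Ch^{-3}$. The operator $e^{\nu t\Delta}\Pi\nabla\cdot$ has norm at most $Ct^{-7/8}$ from $L^2$ to $L^4$, from $L^4$ to $L^\infty$, and from $L^\infty$ to $C^{3/4}$. Using~\eqref{eq:duhamel} with $t_0=0$, $t_1/3$, and $2t_1/3$ in turn, we find that for $t\le t_2$,
\[
\|u^h\|_{L^4}\le Ch^{-4}\ \ (t\ge t_1/3),\qquad\|u^h\|_{L^\infty}\le Ch^{-7}\ \ (t\ge2t_1/3),\qquad\|u^h\|_{C^{3/4}}\le Ch^{-10}\ \ (t\ge t_1).\qedhere
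\]
\end{proof}

\subsection{Convergence of the Jacobians}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
We have $\|Ju^h\cdot\nabla u^h\|_{L^{3/2}}\le C\|\nabla u^h\|_{L^2}^2$, and $e^{\nu t\Delta}\Pi$ gains $3/2$ derivatives in $L^{3/2}$ at the cost of a factor $Ct^{-3/4}$. By~\eqref{eq:energy} and~\eqref{eq:duhamel}, the norm of $u^h-z$ in $L^1([0,t];W^{3/2,3/2})$ has bounded mean. Therefore
\[
\lim_{r\to0}\ \sup_h\ \E\|\nabla u^h-\rho_r*\nabla u^h\|_{L^1([0,t]\times\T^d)}=0 .
\]
By Skorokhod's representation theorem we may assume that $u^h\to u$ in $L^2([0,t]\times\T^d)$ almost surely. Since $u\in L^2H^1$, the last display implies that $Ju^h\to u$ in $L^1([0,t];W^{1,1})$ in probability. It suffices to argue along subsequences on which this convergence is almost sure.

The stability theorem of DiPerna and Lions~\cite{DL} states that if divergence-free fields converge in $L^1W^{1,1}$, then their flows converge in measure at each time. All the flows preserve volume. Approximating $\nabla u$ in $L^1$ by continuous functions, we deduce that
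\[
\int_0^t\fint\big|\nabla Ju^h(t',\Phi^h_{t'}(x))-\nabla u(t',\Phi_{t'}(x))\big|\,\dif x\,\dif t'\to0 .
\]
Gr\"onwall's inequality applied to~\eqref{eq:jacobian} now shows that $A^h_t\to A_t$ in measure on $\T^d$. These matrices have determinant one, so their inverse transposes converge as well.
\end{proof}

\end{document}
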